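\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{ex}{Example}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\CD}{\textup{CD}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}

\title{Ahlfors regular conformal dimension and measure equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that measure equivalent hyperbolic groups have boundaries of the same Ahlfors regular conformal dimension, as soon as one of the two dimensions exceeds $2$. More generally, above $2$ the conformal dimension cannot increase when passing to a hyperbolic measure subgroup. We assume neither integrability of the coupling nor any property of the boundaries.
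\end{abstract}

\tableofcontents

\section{Introduction}

A compact metric space is Ahlfors $s$-regular if some measure gives mass comparable to $r^s$ to every ball whose radius $r$ is at most the diameter. The \emph{Ahlfors regular conformal dimension} of a non-elementary hyperbolic group $\Gamma$ is
$$\CD(\Gamma)=\inf\{s : \partial\Gamma \text{ has an Ahlfors $s$-regular metric quasisymmetric to a visual one}\}.$$
This number goes back to Pansu \cite{Pan89} and, in this form, to Bourdon and Pajot \cite{BP03}. It is finite and invariant under quasi-isometries. We compare it with the measurable analogue of quasi-isometry introduced by Gromov \cite{Gro93}.

\begin{defin}\label{def-ME}
A countable group $\Gamma$ is a \emph{measure subgroup} of a countable group $\Lambda$ if there are commuting measure preserving actions of $\Gamma$ and $\Lambda$ on a non-zero standard $\sigma$-finite measure space $(\Omega,\nu)$, with measurable fundamental domains $Y$ for $\Gamma$ and $X$ for $\Lambda$, such that $\nu(X)<\infty$. The space $\Omega$ is called a \emph{coupling}. If also $\nu(Y)<\infty$, the groups are \emph{measure equivalent}.
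\end{defin}

Measure equivalence forgets much of the geometry of a group, see \cite{Fur11}. It does not even preserve hyperbolicity, and Mineyev, Monod and Shalom \cite{MMS04} asked what part of hyperbolic geometry it can detect. The conformal dimension is a natural candidate. To our knowledge the only result on it is due to Das \cite{Das18}. He proved invariance for Coxeter groups whose boundaries have the combinatorial Loewner property, under couplings that are $L^p$-integrable for large $p$. Integrability is also assumed in the related results of \cite{BFS13}, \cite{Bow17}, \cite{DKLT24} and \cite{MdlS20}.

Our aim is to treat all hyperbolic groups and all couplings.

\begin{theorem}\label{thm-ME}
Let $\Gamma$ and $\Lambda$ be measure equivalent non-elementary hyperbolic groups. If $\CD(\Gamma)>2$ then $\CD(\Lambda)=\CD(\Gamma)$.
\end{theorem}

Some lower bound on the dimension is necessary.

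\begin{ex}\label{ex-surface}
Non-abelian free groups of finite rank and closed hyperbolic surface groups are lattices in $\mathrm{PSL}_2(\mathbb{R})$, so they are measure equivalent. Their conformal dimensions are $0$ and $1$.
\end{ex}

Theorem \ref{thm-ME} follows by applying the next statement in both directions.

\begin{theorem}\label{thm-sub}
Let $\Gamma$ and $\Lambda$ be non-elementary hyperbolic groups. If $\Gamma$ is a measure subgroup of $\Lambda$ then
$$\CD(\Gamma)\le\max\{2,\CD(\Lambda)\}.$$
\end{theorem}

Known estimates of the conformal dimension thus become obstructions to measure equivalence.

\begin{ex}
The conformal dimension is unbounded among hyperbolic right-angled Coxeter groups with Pontryagin sphere boundary \cite{CDSS25}. So these groups form infinitely many measure equivalence classes, and no hyperbolic group has all of them as measure subgroups. Similarly, fix the number of generators and a density in $(0,1/2)$. The conformal dimension of a random group is then comparable to the length of the relators, by the work of Mackay and Frost, see \cite{Fro22}. Hence, with probability tending to $1$, a random group is not a measure subgroup of one whose relators are shorter by a large fixed factor.
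\end{ex}

The proof starts from the idea behind Cavallucci's semicontinuity theorem \cite{Cav22}, which builds on \cite{BK13} and \cite{Car13}. Below the conformal dimension, the combinatorial moduli of a fixed finite family of annuli cannot all be small, at any level. In \cite{Cav22} this bound is passed to a Gromov--Hausdorff limit. We use it to find levels at which the modulus dominates all the previous ones. At such a level the random path dual to the modulus must meet many of its own translates, so the translates can be glued along a tree (Sections \ref{sec-modulus} and \ref{sec-trees}). The tree leaves enough room to avoid the places where the coupling distorts distances badly. A trace estimate in a finite von Neumann algebra then takes the place of integrability (Section \ref{sec-proof}).

Several ingredients come from elsewhere. Extracting well spread curve families from the modulus goes back to Keith and Laakso \cite{KL04}. Our test functions are those of \cite{BP03}. The use of bounded cocycles to cross an arbitrary coupling is in the spirit of \cite{MMS04}, and the neglect of operators of small rank is in the spirit of \cite{Gab02} and \cite{Tho08}. The percolation argument is due to H\"aggstr\"om \cite{Hag97}, see also \cite{BLPS99}.

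\section{Preliminaries}

Word metrics are denoted by $d$, and $|g|=d(1,g)$. We write $S_k$ for the sphere of radius $k$ about $1$, and $p'$ for the exponent conjugate to $p$. For a function $w$ on a group we put $gw=w(g^{-1}\,\cdot)$.

\subsection{Hyperbolic groups}

Let $\Gamma$ be a non-elementary hyperbolic group. We fix $\delta\geq 1$ such that the Gromov products satisfy
$$(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta,\qquad |(x|y)_o-d(o,[x,y])|\le\delta .$$
We also fix $b>1$ close to $1$ and a visual metric $D$ on $\partial\Gamma$ comparable to $b^{-(\cdot|\cdot)_1}$. The space $(\partial\Gamma,D)$ is doubling, uniformly perfect and quasi-selfsimilar, see \cite{Kle06}.

For each $g\ne1$ choose a neighbour of length $|g|-1$ as its parent. This defines a spanning tree of geodesics, and $y(k)\in S_k$ denotes the ancestor of $y$ at level $k$. For every $\zeta\in\partial\Gamma$ we fix a ray $\zeta(0),\zeta(1),\dots$ of this tree converging to $\zeta$. The following facts are standard \cite{CDP90}.

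\begin{itemize}
\item[(H1)] An upper bound on $b^kD(\zeta,\zeta')$ gives an upper bound on $d(\zeta(k),\zeta'(k))$, and conversely.
\item[(H2)] There is $C_1$ such that, if $g=\zeta_0(k)$ and $\zeta,\zeta'\in\overline B(\zeta_0,2b^{-k})$, then
$$C_1^{-1}b^kD(\zeta,\zeta')\le D(g^{-1}\zeta,g^{-1}\zeta')\le C_1b^kD(\zeta,\zeta'),$$
and $d\big(g\cdot(g^{-1}\zeta)(m),\zeta(k+m)\big)\le C_1$ for all $m\ge0$.
\item[(H3)] If $(x_{i-1}|x_{i+1})_{x_i}\le R'$ and $d(x_i,x_{i+1})\ge 2R'+10\delta$ for all $i$, then every $x_i$ is within $R'+10\delta$ of $[x_0,x_k]$.
\item[(H4)] There is $C$ such that $b^{-(x_0|x_k)_o}\le C\sum_i b^{-(x_i|x_{i+1})_o}$ for all $o,x_0,\dots,x_k\in\Gamma$.
\end{itemize}

\begin{lemma}\label{lem-AR}
Let $D'$ be an Ahlfors $s$-regular metric quasisymmetric to $D$, let $A\ge1$, and let $r(\zeta,k)$ be the $D'$-diameter of the $D$-ball $\overline B(\zeta,Ab^{-k})$. There are $c,C>0$ such that
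$$ce^{-Ck}\le r(\zeta,k)\le Ce^{-ck}\qquad\text{and}\qquad \sum_{g\in S_k}\ \sup_{\zeta(k)=g}r(\zeta,k-1)^s\le C .$$
\end{lemma}

\begin{proof}
A quasisymmetry between bounded uniformly perfect spaces is bi-H\"older \cite[Chapter 11]{Hei01}, which gives the first claim. By quasisymmetry, $B(\zeta,b^{-k})$ contains a $D'$-ball of radius $c\,r(\zeta,k-1)$. If we choose one $\zeta$ for each $g$, these balls have bounded overlap by (H1). Summing their measures gives the second claim.
\end{proof}

\subsection{Couplings}\label{sec-couplings}

Let $\Omega$ be as in Definition \ref{def-ME}, with $\nu(X)=1$. The quotient $\overline\Omega=\Omega/\Lambda$ is identified with $X$, and $\Gamma$ preserves its probability measure. Subsets of $\overline\Omega$ and functions on it are viewed as $\Lambda$-invariant objects on $\Omega$. For $\omega\in\Omega$ define $f_\omega\colon\Gamma\to\Lambda$ by $g^{-1}\omega\in f_\omega(g)X$. Then
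$$f_{\lambda\omega}(g)=\lambda f_\omega(g),\qquad f_{g^{-1}\omega}(h)=f_\omega(gh),\qquad f_\omega(1)=1\ \text{ for }\omega\in X .$$
The fibres of $f_\omega$ are almost surely finite, because $\int_Y\#f_\omega^{-1}(\lambda)\,d\nu=\nu(\lambda X)=1$. Since $X$ is a fundamental domain, every $\Psi\colon\Lambda^3\to[0,\infty)$ satisfies
\begin{equation}\label{eq-unfold}
\int_\Omega\Psi\big(f_\omega(1),f_\omega(h),f_\omega(h')\big)\,d\nu=\int_X\sum_{\lambda\in\Lambda}\Psi\big(\lambda,\lambda f_\omega(h),\lambda f_\omega(h')\big)\,d\nu .
\end{equation}
For functions $W$ on $\Gamma$ and $H$ on $\Omega$ we put
$$(W*H)(\omega)=\sum_{x\in\Gamma}W(x)H(x^{-1}\omega),\qquad H^\Sigma(\omega)=\sum_{x\in\Gamma}|H(x^{-1}\omega)| .$$
If $H\in L^1(\Omega)$ then $H^\Sigma$ is finite almost everywhere. For $X_0\subseteq X\cap Y$, the inequalities of H\"older and Young on each $\Gamma$-orbit give
\begin{equation}\label{eq-HY}
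\int_{X_0}|W*H|\,d\nu\le\|W\|_{p'}\|H\|_{L^p(\Omega)},\qquad \|W*H\|_{L^2(\Gamma X_0)}\le\|W\|_2\,\sup_{X_0}H^\Sigma .
\end{equation}

\section{Combinatorial modulus}\label{sec-modulus}

In this section and the next we assume $2<p<\CD(\Gamma)$. Since $p>2$, we can fix an exponent $P$ and an Ahlfors $s$-regular metric $D'$ quasisymmetric to $D$ with
\begin{equation}\label{eq-exponents}
p<P<\CD(\Gamma),\qquad 2s<pP .
\end{equation}
Thus $1<P'<p'<2$. Constants $c,C$ depend only on these data. In particular they do not depend on the parameters $n$ and $\varepsilon$ introduced below.

We use the following uniform bound.

\begin{prop}[{\cite[Proposition 4.4]{Cav22}}]\label{prop-cav}
Let $Z$ be a compact, perfect, quasi-selfsimilar space with maximal $10^{-k}$-separated subsets $Z_k$, and let $P$ be smaller than its Ahlfors regular conformal dimension. There are $n_0$ and $\lambda_0>0$ such that for every $k\ge1$ some $i\le n_0$ and $y\in Z_i$ have the following property. Let $F\colon Z_{i+k}\to[0,\infty)$ have sum at least $1$ along every chain in $Z_{i+k}$, with steps at most $20\cdot10^{-i-k}$, from $\overline B(y,3\cdot10^{-i})$ to the complement of $B(y,4\cdot 10^{-i})$. Then $\sum F^P\ge\lambda_0$.
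\end{prop}

We apply it to $(\partial\Gamma,D)$ and put $d_0=\min\{10^{-n_0},C_1^{-1}\}$. An \emph{$n$-path} is a finite sequence $\gamma=(\zeta_i)$ in $\partial\Gamma$ with $D(\zeta_i,\zeta_{i+1})\le b^{-n}$. It is \emph{long} if its diameter is at least $d_0$. Let
$$M_n=\min\Big\{\|\rho\|_P^P\ :\ \rho\colon S_n\to[0,\infty),\ \sum_i\rho(\zeta_i(n))\ge1\text{ for every long $n$-path}\Big\},$$
and let $\rho_n$ realize the minimum.

\begin{lemma}\label{lem-record}
There is $C_2$ such that infinitely many $n$ satisfy $M_m\le C_2M_n$ for all $m\le n$.
\end{lemma}

\begin{proof}
Given $n$, take the least $k\ge1$ with $20\cdot10^{-k}\le b^{-n}$. The chains of Proposition \ref{prop-cav} are long $n$-paths, so the proposition applies to $F(\zeta)=\rho_n(\zeta(n))$. By (H1) and the doubling property, $\zeta\mapsto\zeta(n)$ is boundedly many-to-one on $Z_{i+k}$. Hence $M_n\ge c$ for all $n$. If $(M_n)$ is bounded, every $n$ works. Otherwise take the indices at which it reaches a new maximum.
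\end{proof}

From now on $n$ is a large integer given by Lemma \ref{lem-record}. To a long $n$-path associate the vector $y\mapsto\#\{i:\zeta_i(n)=y\}$ on $S_n$. By the Hahn--Banach theorem, the convex hull of these vectors is at $\ell^{P'}$-distance at most $M_n^{-1/P}$ from $0$. So there is a \emph{random} long $n$-path $\gamma$, taking finitely many values, such that
\begin{equation}\label{eq-dual}
\sigma(y):=\E\,\#\{i:\zeta_i(n)=y\}\qquad\text{satisfies}\qquad\|\sigma\|_{P'}\le2M_n^{-1/P}.
\end{equation}
Let $\mu$ be the probability measure on $S_n$ proportional to $\sigma^{P'}$.

Fix an integer $k_0$ with $b^{k_0}\ge C_1$. For $k\le n-k_0$, a \emph{$k$-piece} of $\gamma$ is a run of consecutive points, in either direction, which starts at some $\zeta$ and ends with the first point at distance at least $b^{-k}$ from $\zeta$. It lies in $\overline B(\zeta,2b^{-k})$. Its \emph{base} is $g=\zeta(k)$. The \emph{label} of one of its points $\zeta_i$ is
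$$(g^{-1}\zeta_i)(m)\in S_m,\qquad\text{where } m=n-k-k_0 .$$
By (H2), $g^{-1}$ sends the piece to a long $m$-path. Therefore
\begin{equation}\label{eq-piece}
\sum_{\zeta_i\text{ in the piece}}\rho_m(\text{label of }\zeta_i)\ge1 .
\end{equation}
Let $\sigma(g,v)$ be the expected number of indices $i$ such that $\zeta_i$ lies in some $k$-piece with base $g$ and has label $v$. For such an index, (H1) and (H2) show that $y=\zeta_i(n)$ is within $C$ of $gv$ and belongs to
$$U(g):=\{y\in S_n: d(y(k),g)\le C_3\},$$
for a suitable constant $C_3$. Hence $\sum_v\sigma(g,v)^{P'}\le C\sum_{y\in U(g)}\sigma(y)^{P'}$. Together with \eqref{eq-dual} and $M_m\le C_2M_n$, this gives
\begin{equation}\label{eq-key}
\|\rho_m\|_P^{P'}\sum_{v\in S_m}\sigma(g,v)^{P'}\le C\,\mu(U(g)).
\end{equation}
This inequality is the reason for our choice of $n$.

We now look at $\gamma$ at coarser levels. The set $I_k$ of \emph{stopping indices} of level $k$ is defined recursively. It contains $0$, and the successor of $i\in I_k$ is the first $j>i$ with $D(\zeta_i,\zeta_j)\ge b^{-k}$, if there is one. For $g\in S_k$ we put
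$$w_\gamma(g)=\#\{i\in I_k:\zeta_i(k)=g\}.$$

\begin{prop}\label{prop-sum}
We have $\sum_{|g|\le n/2}(\E w_\gamma(g))^{p'}\le C$.
\end{prop}

\begin{proof}
The case $I_k=\{0\}$ occurs only for boundedly many $k$ and contributes a bounded amount, so we disregard it. Fix $g\in S_k$ with $k\le n/2$. To each index counted by $w_\gamma(g)$ attach the stretch of $\gamma$ between it and an adjacent element of $I_k$. Each stretch has diameter between $b^{-k}$ and $4b^{-k}$, and each index lies in at most four of them.

Let $J$ be an integer to be chosen. There is $C_4$, independent of $J$, with the following property: if $\zeta$ lies in one of the stretches and $y\in U(\zeta(k+J))$, then $y(k)$ belongs to
$$\mathcal N(g)=\{g'\in S_k:d(g,g')\le C_4\}.$$
Let $N_0$ be a uniform bound for $\#\mathcal N(g)$. Write $\mu[x]$ for the measure of the set of descendants of $x$ in $S_n$. For $g'\in S_k$ let $g'_*\in S_{k+J}$ be a descendant maximizing $\mu[\,\cdot\,]$, and put $\beta(g')=\mu[g']-\mu[g'_*]$. If there is no such descendant, put $\beta(g')=0$.

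As $n$ is large, each stretch contains $N_0+1$ points at mutual distance at least $b^{-k}/(2N_0)$. By (H1) we can fix $J$ so large that their vertices at level $k+J$ are more than $2C_3$ apart, and that $b^{-J}\le1/2$. One of these vertices, say $x$, is then more than $C_3$ away from $g'_*$ for all $g'\in\mathcal N(g)$. So
\begin{equation}\label{eq-light}
\mu(U(x))\le\sum_{g'\in\mathcal N(g)}\beta(g'),
\end{equation}
and the stretch contains a $(k+J)$-piece with base $x$.

Apply \eqref{eq-piece} to these pieces and take expectations. Sums over $x$ below run over the vertices of $S_{k+J}$ that satisfy \eqref{eq-light} and are within $J+C$ of $g$. There are boundedly many of them. With $m=n-k-J-k_0$, H\"older's inequality and \eqref{eq-key} give
$$\E w_\gamma(g)\le4\sum_x\sum_{v\in S_m}\rho_m(v)\sigma(x,v)\le C\Big(\sum_{g'\in\mathcal N(g)}\beta(g')\Big)^{1/P'}.$$

It remains to bound $\sum\beta(g')^{1+\tau}$, where $1+\tau=p'/P'\in(1,2)$. Summing over the descendants $z\in S_{k+J}$ of $g'$ and using concavity, we get
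$$\mu[g']^{1+\tau}-\sum_z\mu[z]^{1+\tau}\ge\mu[g']\big(\mu[g']^\tau-\mu[g'_*]^\tau\big)\ge\tau\beta(g')^{1+\tau}.$$
The sum of the left side over all $g'$ and all $k$ telescopes, and is at most $J$.
\end{proof}

By Proposition \ref{prop-sum} we can fix a level $n'\in[n/4,n/2]$ with
\begin{equation}\label{eq-level}
\|\E w_\gamma\one_{S_{n'}}\|_{p'}^{p'}\le C/n .
\end{equation}
From now on $w_\gamma$ is set to zero beyond level $n'$. The \emph{cone} of $\gamma$ is
$$K(\gamma)=\{\zeta_i(k): \zeta_i\in\gamma,\ k\le n'\}.$$
It is a union of geodesics issuing from $1$. It contains the support of $w_\gamma$ and lies within bounded distance of that support. Note also that $w_\gamma(1)\ge1$.

\section{Trees of paths}\label{sec-trees}

We glue translated copies of the random path $\gamma$ at points with equal labels. Let $\varepsilon>0$ be small, and let $n$ be large in terms of $\varepsilon$.

\subsection{Marks}

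For $\zeta\in\partial\Gamma$ let $k(\zeta)$ be the least $k$ such that $\overline B(\zeta,2b^{-k})$ has $D'$-diameter at most $\varepsilon$. Let $\A$ be the set of all the vertices $\zeta(k(\zeta))$. It does not depend on $n$. By Lemma \ref{lem-AR}, $k(\zeta)$ tends to infinity uniformly as $\varepsilon\to0$, and
\begin{equation}\label{eq-A}
k(\zeta)\le\ell:=\lceil C\log(1/\varepsilon)\rceil,\qquad|\A|\le C\ell\varepsilon^{-s}.
\end{equation}

In each value of $\gamma$ choose three subpaths, indexed by \emph{colours} $\iota\in\{1,2,3\}$, whose diameters and mutual distances are at least $d_0/20$. Their $D'$-diameters are at least $c$ and their steps have $D'$-length at most $\varepsilon$. So each contains at least $c/\varepsilon$ points $\zeta$ at mutual $D'$-distance larger than $2\varepsilon$. Choose a $k(\zeta)$-piece of $\gamma$ starting at each of them. Pieces of the same colour are disjoint.

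A \emph{marked path} $\Xi$ is obtained as follows. Sample $\gamma$. For each colour independently, pick one of the chosen pieces uniformly. Then pick one of its indices, with probability proportional to the value of $\rho_m$ at its label. Call this index the \emph{mark} of colour $\iota$. Denote its label by $v_\iota$ and the base of the piece by $A_\iota\in\A$. The label determines $|A_\iota|=n-k_0-|v_\iota|$. Since the three subpaths are far apart, there is a constant $R_0$ with
\begin{equation}\label{eq-apart}
(A_\iota|A_{\iota'})_1\le R_0\qquad\text{for }\iota\ne\iota'.
\end{equation}

Let $\pi_\iota(\,\cdot\,|v)$ be the law of $A_\iota$ conditioned on $v_\iota=v$. The next lemma says that a typical label is shared by many bases.

\begin{lemma}\label{lem-overlap}
We have $\E\,\|\pi_\iota(\,\cdot\,|v_\iota)\|_{P'}\le C\ell\varepsilon$.
\end{lemma}

\begin{proof}
By \eqref{eq-piece} and the disjointness of the pieces,
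$$\Prob(A_\iota=g,\ v_\iota=v)\le C\varepsilon\,\rho_m(v)\,\sigma(g,v).$$
So the expectation is at most
$$C\varepsilon\sum_{k\le\ell}\sum_{v\in S_m}\rho_m(v)\Big(\sum_{g\in S_k}\sigma(g,v)^{P'}\Big)^{1/P'}\le C\varepsilon\sum_{k\le \ell}\Big(\sum_{g\in S_k}\mu(U(g))\Big)^{1/P'},$$
by H\"older's inequality and \eqref{eq-key}. For fixed $k$ the sets $U(g)$ have bounded overlap.
\end{proof}

\subsection{Gluing}

Let $\T$ be the free product of three groups of order two, with generators named by the colours. We view it as a $3$-regular tree with root $o$ and edges $\{t,t\iota\}$.

We place a marked path $\Xi_t$, with underlying path $\gamma_t$, at each vertex. First sample $\Xi_o$. If $t\iota$ is a child of $t$, sample $\Xi_{t\iota}$ from the law of a marked path conditioned to have the same label of colour $\iota$ as $\Xi_t$, independently of the other choices. Given their common label, two adjacent marked paths are independent and equally distributed. So the field $(\Xi_t)$ is Markov and its law is invariant under $\T$.

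Define positions $g_t\in\Gamma$ by
$$g_o=1,\qquad g_t\,A_\iota(\Xi_t)=g_{t\iota}\,A_\iota(\Xi_{t\iota}).$$
The increments $g_t^{-1}g_{t\iota}$ lie in $\A\A^{-1}$. Put $R=2R_0+20\delta$. An edge $\{t,t'\}$ of colour $\iota$ and common label $v$ is \emph{regular} if
\begin{itemize}
\item[(R1)] $\pi_\iota(g|v)\le\varepsilon^{1/2}$ for all $g$;
\item[(R2)] $d(g_{t'},g_tK(\gamma_t))\ge R$ and $d(g_t,g_{t'}K(\gamma_{t'}))\ge R$.
\end{itemize}

\begin{lemma}\label{lem-regular}
The probability that a given edge is not regular tends to $0$ with $\varepsilon$, uniformly in $n\ge n(\varepsilon)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-overlap}, (R1) fails with probability at most $C\ell\varepsilon^{1/2}$. By symmetry it suffices to treat the first half of (R2). Put $A=A_\iota(\Xi_t)$, and let $N$ be the number of $a\in\A$ with $d(Aa^{-1},K(\gamma_t))<R$. Given $\Xi_t$, the base $A_\iota(\Xi_{t'})$ has law $\pi_\iota(\,\cdot\,|v)$. So the conditional probability of failure is at most
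\begin{equation}\label{eq-fail}
\|\pi_\iota(\,\cdot\,|v)\|_{P'}\,N^{1/P}.
\end{equation}
Let $E$ be the $(R+C)$-neighbourhood of $\A\A^{-1}$. Then $N\le C\sum_{x\in E}w_{\gamma_t}(x)$. Proposition \ref{prop-sum} and \eqref{eq-A} give
$$\E N\le C|E|^{1/p}\le C\ell\varepsilon^{-2s/p}.$$
Let $\vartheta>0$. By Markov's inequality and Lemma \ref{lem-overlap}, outside an event of probability $C\varepsilon^\vartheta$ the quantity \eqref{eq-fail} is at most $\ell^2\varepsilon^{1-2s/(pP)-2\vartheta}$. By \eqref{eq-exponents} the exponent is positive for small $\vartheta$.
\end{proof}

Let $\mathcal R_t$ be the event that all the edges between $o$ and $t$ are regular.

\begin{prop}\label{prop-decay}
If $\varepsilon$ is small enough, the following hold for every $t\in\T$ at distance $k$ from $o$.
\begin{itemize}
\item[(i)] For all $g\in\Gamma$ we have $\Prob(\mathcal R_t,\ g_t=g\mid\Xi_o)\le|\A|^2\,16^{-k}$.
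\item[(ii)] Let $\varphi_\gamma\ge0$ be a function supported in $K(\gamma)$, for each value of $\gamma$. Then
$$\big\|\E[\one_{\mathcal R_t}\,g_t\varphi_{\gamma_t}]\big\|_{p'}\le|\A|^2\,4^{-k}\,\|\E\varphi_\gamma\|_{p'} .$$
\end{itemize}
\end{prop}

\begin{proof}
We may assume $k\ge1$. Let $\mathbf g=(g_0,\dots,g_k)$ be the sequence of positions from $o$ to $t$, and suppose that $\mathcal R_t$ holds.

Let $y_i$ be the vertex shared by the definition of the positions at the $i$-th edge, so that $y_i=g_iA=g_{i+1}A'$ for the two bases $A,A'$. The geodesics $[g_i,y_i]$ and $[g_{i+1},y_i]$ lie in the two translated cones. So (R2) gives
$$(g_{i+1}|y_i)_{g_i}\ge R-\delta,\qquad (g_i|y_i)_{g_{i+1}}\ge R-\delta.$$
By \eqref{eq-apart} we have $(y_{i-1}|y_i)_{g_i}\le R_0$, and therefore $(g_{i-1}|g_{i+1})_{g_i}\le R_0+2\delta$.

Now let $x\in g_kK(\gamma_t)$. By (R2) we have $d(g_{k-1},x)\ge R$ and $(g_k|x)_{g_{k-1}}\ge R-\delta$. Hence $(g_{k-2}|x)_{g_{k-1}}\le R_0+3\delta$ if $k\geq2$. So (H3) applies to $g_0,\dots,g_{k-1},x$, and all these points lie within $C$ of $[1,x]$. Consecutive positions are at most $2\ell$ apart, and the last increment lies in $\A\A^{-1}$. Consequently each $x\in\Gamma$ is compatible with at most
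$$N_k=|\A|^2(C_5\ell)^k$$
sequences $\mathbf g$, where $C_5$ does not depend on $\varepsilon$. We take $\varepsilon$ so small that $C_5\ell\varepsilon^{1/2}\le4^{-p}$.

Given the marked path at one end of an edge, the increment determines the base at the other end. Let $\mathcal R(\mathbf g)$ be the event that $\mathcal R_t$ holds with a prescribed sequence $\mathbf g$. By (R1) and the Markov property, read in either direction,
$$\Prob(\mathcal R(\mathbf g)\mid\Xi_o)\le\varepsilon^{k/2},\qquad\Prob(\mathcal R(\mathbf g)\mid\Xi_t)\le\varepsilon^{k/2}.$$
Taking $x=g_k$, the first bound proves (i).

For (ii), put $\varphi_{\mathbf g}=\E[\one_{\mathcal R(\mathbf g)}\varphi_{\gamma_t}]$. Then $\varphi_{\mathbf g}\le\varepsilon^{k/2}\E\varphi_\gamma$ and $\sum_{\mathbf g}\varphi_{\mathbf g}\le\E\varphi_\gamma$. At each point at most $N_k$ of the functions $g_k\varphi_{\mathbf g}$ are non-zero. Hence
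$$\Big\|\sum_{\mathbf g}g_k\varphi_{\mathbf g}\Big\|_{p'}^{p'}\le N_k^{p'-1}\sum_{\mathbf g}\|\varphi_{\mathbf g}\|_{p'}^{p'}\le(N_k\varepsilon^{k/2})^{p'-1}\|\E\varphi_\gamma\|_{p'}^{p'}.$$
Since $(p'-1)/p'=1/p$, this proves (ii).
\end{proof}

\subsection{Fillings}

A \emph{line} is a geodesic segment $t_{-n},\dots,t_n$ of $\T$ with $t_0=o$. To a line we associate two functions on $\Gamma$:
$$W=\sum_{|i|\le n}g_{t_i}w_{\gamma_{t_i}},\qquad W'=\sum_{|i|\le n}g_{t_i}(w_{\gamma_{t_i}}\one_{S_{n'}})+\sum_{i=\pm n}g_{t_i}w_{\gamma_{t_i}} .$$
Define $\overline W$ and $\overline W{}'$ by the same formulas, but summing over all $t$ with $|t|\le n$, respectively $|t|=n$, multiplying each term by $\one_{\mathcal R_t}$, and taking expectations. These are deterministic, finitely supported functions.

Suppose that on some event a line with regular edges has been selected, by any rule. Then the expectations of $W$ and $W'$ over this event are pointwise at most $\overline W$ and $\overline W{}'$. There are $3\cdot2^{k-1}$ vertices at distance $k\geq1$ from $o$. So Propositions \ref{prop-sum} and \ref{prop-decay} and \eqref{eq-level} give, for fixed small $\varepsilon$,
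\begin{equation}\label{eq-W}
\sup_n\|\overline W\|_{p'}<\infty,\qquad\lim_{n\to\infty}\|\overline W{}'\|_{p'}=0 .
\end{equation}
As $p'<2$, the same holds for the $\ell^2$-norms.

For an antisymmetric function $\alpha$ of two variables we write
$$\partial\alpha(x,y,z)=\alpha(x,y)+\alpha(y,z)+\alpha(z,x).$$

\begin{lemma}\label{lem-fill}
There is $L=L(\varepsilon)\ge2\ell$ with the following property. For every line there are integers $c(x,h)$, for $x\in\Gamma$ and $|h|\le L$, with $|c(x,h)|\le3W'(x)$, such that every antisymmetric $\alpha\colon\Gamma^2\to\mathbb R$ satisfies
$$\Big|\sum_{i=-n}^{n-1}\alpha(g_{t_i},g_{t_{i+1}})-\sum_{x,h}c(x,h)\alpha(x,xh)\Big|\le6\sum_xW(x)\sum_{|h|,|h'|\le L}|\partial\alpha(x,xh,xh')| .$$
\end{lemma}

\begin{proof}
For $|i|<n$, run through the indices of $\gamma_{t_i}$ from the mark of the edge $\{t_{i-1},t_i\}$ to the mark of the edge $\{t_i,t_{i+1}\}$. For $i=\pm n$ take only the one relevant mark. Concatenate these lists. If the $j$-th entry is an index of $\gamma_t$ and $0\le k\le n'$, put $x(j,k)=g_t\zeta_{j'}(k)$, where $j'$ is the last stopping index of level $k$ in $\gamma_t$ not exceeding that index.

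We claim that adjacent points of this rectangular grid are at distance at most $4\ell+C$. Within one path this follows from (H1). At a junction, let $\zeta\in\gamma_t$ and $\zeta'\in\gamma_{t'}$ be the marked points, $v$ their common label and $y=g_tA=g_{t'}A'$ the shared vertex. We have $|A|=|A'|=:k_1\le\ell$. For $k_1\le k\le n'$, (H2) shows that both $g_t\zeta(k)$ and $g_{t'}\zeta'(k)$ are within $C_1$ of $y\cdot v(k-k_1)$. For $k\le k_1$ they are at most $4\ell$ apart. This proves the claim, and we put $L=2(4\ell+C)$.

The circulation of $\alpha$ around the grid is the sum of its circulations around the squares. A square contributes only if it lies at a junction, or if it crosses a stopping index at one of its two levels. Assign it to one of its corners, which in the second case is the stopping vertex. Each $x$ receives at most $3W(x)$ squares. The circulation around a square is a sum of two values of $\partial\alpha$ based at the chosen corner. This gives the right side.

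The side $k=0$ of the grid gives the first sum on the left. The other three sides give the second sum, if we base each non-trivial step at a stopping vertex in the same way. Each $x$ is used at most $3W'(x)$ times.
\end{proof}

\section{Invariance of the conformal dimension}\label{sec-proof}

We first prepare test functions on $\Lambda$, and then the lemma that replaces integrability.

Let $p>\CD(\Lambda)$, and fix on $\partial\Lambda$ an Ahlfors regular metric $D_\Lambda$ of dimension smaller than $p$, quasisymmetric to a visual one. For $a\in\Lambda$ choose $\hat a\in\partial\Lambda$ with $(a|\hat a)_1\ge|a|-C$. Put $r(a)=r(\hat a,|a|)$, in the notation of Lemma \ref{lem-AR} for $\Lambda$ with a large constant $A$. That lemma gives $r(a)\le Ce^{-c|a|}$ and $r\in\ell^p(\Lambda)$.

For $z\in\partial\Lambda$ and $\kappa>0$ we define
$$u(a)=D_\Lambda(z,\hat a),\qquad\chi(x)=\operatorname{sign}(x)\max\{|x|-\kappa,0\},\qquad\alpha(a,a')=\chi\big(u(a')-u(a)\big).$$
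We also put $\eta(\kappa)=\|\min\{3\kappa,2r\}\|_p$, which tends to $0$ with $\kappa$.

\begin{lemma}\label{lem-test}
There is $C_\kappa$ such that for all $a,a',a''\in\Lambda$, summing over $\lambda\in\Lambda$:
\begin{itemize}
\item[(i)] $\sum|\alpha(\lambda a,\lambda a')|\le C_\kappa(1+d(a,a'))$;
\item[(ii)] $\sum|u(\lambda a')-u(\lambda a)-\alpha(\lambda a,\lambda a')|^p\le\eta(\kappa)^p(1+d(a,a'))$;
\item[(iii)] $\sum|\partial\alpha(\lambda a,\lambda a',\lambda a'')|^p\le\eta(\kappa)^p$;
\item[(iv)] $\sum|\partial\alpha(\lambda a,\lambda a',\lambda a'')|\le C_\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
If $v$ is a vertex of $[a,a']$ closest to $1$, then $(a|v)_1$ and $(a'|v)_1$ are at least $|v|-C$. For $A$ large this gives $|u(a)-u(a')|\le r(v)$. The set $V=\{r>\kappa\}$ is finite, the function $u$ is bounded, and $|x-\chi(x)|=\min\{\kappa,|x|\}$. Summing over the translates of the geodesic yields (i) and (ii).

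Let $y$ be a centre of the triangle $a,a',a''$. At least two of the three vertices have Gromov product at least $|y|-C$ with $y$, seen from $1$. So the values of $u$ at these two vertices differ by at most $r(y)$. The function $\chi$ is odd and $1$-Lipschitz. Hence $x_1+x_2+x_3=0$ implies $|\sum\chi(x_i)|\le\min\{3\kappa,2|x_1|,2|x_2|,2|x_3|\}$. It follows that
$$|\partial\alpha(\lambda a,\lambda a',\lambda a'')|\le\min\{3\kappa,2r(\lambda y)\},$$
which proves (iii).

Finally, the left side vanishes unless $\lambda$ sends a vertex of one of the sides into $V$. There are boundedly many such vertices at each distance $k$ from $y$. Each of them accounts for $|V|$ elements $\lambda$, and these satisfy $|\lambda y|\ge k-C_\kappa$. The exponential decay of $r$ gives (iv).
\end{proof}

In the next lemma $\Omega$ is a coupling as in Section \ref{sec-couplings}, and $X_0\subseteq X\cap Y$.

\begin{lemma}\label{lem-rank}
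Let $F_1,\dots,F_N$ be measurable functions on $\Omega$. Let $G_1\subseteq G_2\subseteq\cdots$ exhaust $\overline\Omega$, and assume that each $(F_i\one_{G_j})^\Sigma$ is bounded on $X_0$. Consider functions
$$\Phi_n(\omega)=\sum_{i=1}^N\sum_{x\in\Gamma}c_{n,i}(x,\omega)F_i(x^{-1}\omega),$$
where the coefficients are $\Lambda$-invariant and $|c_{n,i}(x,\cdot)|\le E_n(x)$. Assume that each $E_n$ is finitely supported and that $\|E_n\|_2\to0$. If $(\Phi_n)$ is bounded in $L^2(\Gamma X_0)$, then $\int_{X_0}\Phi_n\,d\nu\to0$.
\end{lemma}

\begin{proof}
Let $\mathcal M=L^\infty(\overline\Omega)\rtimes\Gamma$ be the crossed product von Neumann algebra, with its finite trace $\operatorname{tr}$. Since $X_0\subseteq X\cap Y$, the space $L^2(\Gamma X_0)$ is the left $\mathcal M$-module $L^2(\mathcal M)\one_{X_0}$. In particular every projection $\Pi\in\mathcal M$ satisfies $\|\Pi\one_{X_0}\|^2\le\operatorname{tr}\Pi$. The coefficients $c_{n,i}$ define elements $B_{n,i}\in\mathcal M$ that are finite sums, and $\Phi_n=\sum_iB_{n,i}F_i$ pointwise.

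Fix $j$, and let $\theta_j$ be the measure of $G_j^c$ in $\overline\Omega$. By \eqref{eq-HY}, the function $\Phi_n'=\sum_iB_{n,i}(F_i\one_{G_j})$ tends to $0$ in $L^2(\Gamma X_0)$. Put $\Phi_n''=\Phi_n-\Phi_n'$.

For $j'>j$, let $O\subseteq\overline\Omega$ be the set of $\omega$ such that $x^{-1}\omega\in G_{j'}$ for all $x$ in the support of $E_n$. Then
$$\one_O\Phi_n''=\sum_i\big(\one_OB_{n,i}\one_{G_j^c}\big)(F_i\one_{G_{j'}}),\qquad F_i\one_{G_{j'}}\in L^2(\Gamma X_0).$$
The left and right supports of an element of $\mathcal M$ have the same trace. So the join $\Pi$ of the left supports of the $N$ operators $\one_OB_{n,i}\one_{G_j^c}$ has trace at most $N\theta_j$. It fixes $\one_O\Phi''_n$, and therefore
$$|\langle\one_O\Phi_n'',\one_{X_0}\rangle|\le\|\Phi_n''\|\,\|\Pi\one_{X_0}\|\le\|\Phi_n''\|\,(N\theta_j)^{1/2}.$$
As $j'\to\infty$ the sets $O$ exhaust $\overline\Omega$. Hence $\limsup_n|\int_{X_0}\Phi_n|\le(N\theta_j)^{1/2}\sup_n\|\Phi_n\|$. We conclude by letting $j\to\infty$.
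\end{proof}

\subsection{The proof of Theorem \ref{thm-sub}}

Suppose by contradiction that $\max\{2,\CD(\Lambda)\}<p<\CD(\Gamma)$ for some $p$. All the preceding constructions apply with this exponent. We divide the argument into five steps.

\medskip
\noindent\textbf{Step 1:} \emph{the set $X_0$.}

Let $z$ range over a countable dense subset of $\partial\Lambda$, and $\kappa$ over the reciprocals of the positive integers. For $h,h'\in\Gamma$ and $j\in\mathbb N$ we define on $\Omega$
$$F_h(\omega)=\alpha(f_\omega(1),f_\omega(h)),\qquad H_{h,h'}(\omega)=|\partial\alpha(f_\omega(1),f_\omega(h),f_\omega(h'))|,$$
$$G_{h,j}=\{\omega: d(f_\omega(1),f_\omega(h))\le j\}.$$
The sets $G_{h,j}$ are $\Lambda$-invariant. By \eqref{eq-unfold} and Lemma \ref{lem-test}(i),(iv), the countably many functions $F_h\one_{G_{h,j}}$ and $H_{h,h'}$ are integrable.

After translating $Y$ we may assume $\nu(X\cap Y)>0$. So we can choose $X_0\subseteq X\cap Y$ of positive measure on which each of the functions $(F_h\one_{G_{h,j}})^\Sigma$ and $H_{h,h'}^\Sigma$ is bounded. Put $\theta=\nu(X_0)/10$.

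\medskip
\noindent\textbf{Step 2:} \emph{with probability at least $1-3\theta$ there is a line along which $f_\omega$ is Lipschitz.}

Fix $\varepsilon$ so small that Proposition \ref{prop-decay} holds and an edge is irregular with probability at most $\theta/2$. Sample $\omega\in\overline\Omega$ independently of $(\Xi_t)$. An edge $\{t,t'\}$ is \emph{good} if it is regular, $d(f_\omega(g_t),f_\omega(g_{t'}))\le T$, and the fibres of $f_\omega$ through $g_t$ and $g_{t'}$ have at most $T$ elements. These conditions are $\Lambda$-invariant.

Moving the root to $t$ replaces $\omega$ with $g_t^{-1}\omega$ and preserves the joint law. So the good edges form a $\T$-invariant percolation. The increments lie in the finite set $\A\A^{-1}$. Hence we can fix an integer $T$, independent of $n$, such that each edge is good with probability at least $1-\theta$.

In the graph of good edges, repeatedly delete all the vertices of degree at most $1$. Each deleted vertex takes at most one edge with it. If $\xi$ is the probability that $o$ is eventually deleted, the mass transport principle gives
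$$\tfrac32(1-\theta)\le\xi+\tfrac32(1-\xi),$$
that is $\xi\le3\theta$. The remaining graph has minimal degree at least $2$. So, if $o$ survives, there is a line made of good edges. We select the first such line in some fixed order and write $a_i=f_\omega(g_{t_i})$.

\medskip
\noindent\textbf{Step 3:} \emph{there are $z$ and $c_0>0$ such that, for infinitely many $n$,}
\begin{equation}\label{eq-signal}
\int_{X_0}\E\big[\one_{\{o\text{ survives}\}}\,|u(a_n)-u(a_{-n})|\big]\,d\nu\ge c_0 .
\end{equation}

Fix $c_1>0$ such that balls of radius $c_1k$ in $\Lambda$ have at most $C2^k$ elements. Fix $\omega\in X_0$, and let $t,t'\in\T$ satisfy $k=|t|\ge|t'|$ and $o\in[t,t']$. Consider the event that $[o,t]$ is made of good edges and $d(f_\omega(g_t),f_\omega(g_{t'}))\le c_1k$.

Given the marked paths along $[o,t']$, this event confines $g_t$ to a set of at most $CT2^k$ elements. By Proposition \ref{prop-decay}(i) and the Markov property, it has probability at most $CT|\A|^28^{-k}$. For each $k$ there are at most $5\cdot4^k$ pairs $(t,t')$. So there is $k_2$, independent of $n$ and $\omega$, such that outside an event of probability $\theta$ the selected line satisfies
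\begin{equation}\label{eq-separation}
d(a_i,a_{-j})>c_1\max\{i,j\}\qquad\text{whenever }0\le i,j\le n\text{ and }\max\{i,j\}\ge k_2 .
\end{equation}
By Step 2, survival and \eqref{eq-separation} both hold on a set of pairs $(\omega,(\Xi_t))$ with $\omega\in X_0$ whose measure is at least $\nu(X_0)-4\theta\ge\nu(X_0)/2$.

Take such a pair. We have $a_0=1$ and $d(a_i,a_{i+1})\le T$. Let $y$ be a centre of the triangle $1,a_n,a_{-n}$. Apply (H4) in $\Lambda$, with base point $y$, to the chain $a_0,\dots,a_n$. Comparing with a convergent series, we find $i\ge0$ with
$$d(y,a_i)\le T+C\log(i+2).$$
In the same way we find $j\ge0$ with $d(y,a_{-j})\le T+C\log(j+2)$. By \eqref{eq-separation}, $i$ and $j$ are bounded independently of $n$. Hence so are $|y|$ and $(a_n|a_{-n})_1$.

Moreover $|a_{\pm n}|>c_1n$, again by \eqref{eq-separation}. It follows that $D_\Lambda(\hat a_n,\hat a_{-n})\ge c_2$ for large $n$, with $c_2>0$ independent of $n$. Take a finite $(c_2/4)$-net of $\partial\Lambda$ inside our countable set. One of its points $z$ gives $|u(a_n)-u(a_{-n})|\ge c_2/2$. The pigeonhole principle now proves \eqref{eq-signal}. From here on $z$ is fixed and $n$ runs along the corresponding subsequence.

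\medskip
\noindent\textbf{Step 4:} \emph{an application of the filling lemma.}

Let $\psi=0$ if $o$ does not survive. Otherwise let $\psi$ be the sign of $u(a_n)-u(a_{-n})$, computed at the representative of $\omega$ in $X$. Thus $\psi$ and the selected line depend only on $(\Xi_t)$ and on the class of $\omega$ in $\overline\Omega$. Let $c(x,h)$ be given by Lemma \ref{lem-fill} for this line. On the whole of $\Omega$ we define
$$\Theta_n(\omega)=\E\Big[\psi\sum_{i=-n}^{n-1}\alpha(a_i,a_{i+1})\Big],\qquad\Phi_n(\omega)=\sum_{|h|\le L}\sum_x\E[\psi\,c(x,h)]\,F_h(x^{-1}\omega).$$
The coefficients $\E[\psi\,c(x,h)]$ are $\Lambda$-invariant and bounded by $3\overline W{}'(x)$.

Put $H=\sum_{|h|,|h'|\le L}H_{h,h'}$, and apply Lemma \ref{lem-fill} to the function $\alpha(f_\omega(\cdot),f_\omega(\cdot))$. Using also that the line is good and that $w_\gamma(1)\ge1$, we obtain
\begin{equation}\label{eq-compare}
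|\Theta_n-\Phi_n|\le6\,\overline W*H,\qquad|\Theta_n|\le\overline W*\sum_{|h|\le L}|F_h|\one_{G_{h,T}} .
\end{equation}

Define
$$H'(\omega)=\sum_{|h|\le L}\big|u(f_\omega(h))-u(f_\omega(1))-F_h(\omega)\big|\,\one_{G_{h,T}}(\omega).$$
The increments of $u$ along the line telescope. So for $\omega\in X_0$,
$$\Big|\Theta_n(\omega)-\E\big[\one_{\{o\text{ survives}\}}|u(a_n)-u(a_{-n})|\big]\Big|\le(\overline W*H')(\omega).$$
By \eqref{eq-unfold} and Lemma \ref{lem-test}(ii),(iii), the $L^p(\Omega)$-norms of $H$ and $H'$ are at most $C(L,T)\eta(\kappa)$. Combining this with \eqref{eq-signal}, \eqref{eq-HY} and \eqref{eq-W}, we get
$$\int_{X_0}\Phi_n\,d\nu\ge c_0-C'\eta(\kappa),$$
where $C'$ depends neither on $n$ nor on $\kappa$. We fix $\kappa$ so that the right side is at least $c_0/2$.

\medskip
\noindent\textbf{Step 5:} \emph{the contradiction.}

By \eqref{eq-compare}, \eqref{eq-HY}, \eqref{eq-W} and the choice of $X_0$, the sequence $(\Phi_n)$ is bounded in $L^2(\Gamma X_0)$. We apply Lemma \ref{lem-rank} to the functions $F_h$ with $|h|\le L$, the sets $G_j=\bigcap_{|h|\le L}G_{h,j}$, and $E_n=3\overline W{}'$. Its hypotheses hold by Step 1 and \eqref{eq-W}. It gives $\int_{X_0}\Phi_n\,d\nu\to0$, against Step 4. This proves Theorem \ref{thm-sub}, and with it Theorem \ref{thm-ME}. \qed

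\medskip
The inequality $p>2$ was used twice. It provides the exponents \eqref{eq-exponents}, which prevent the glued paths from turning back. It also converts the bounds \eqref{eq-W} into $\ell^2$-bounds, without which Lemma \ref{lem-rank} does not apply. In particular the argument says nothing about two groups whose conformal dimensions are both at most $2$. By Example \ref{ex-surface}, the dimensions can differ in that range.

Our test functions represent classes in the first $\ell^p$-cohomology of $\Lambda$. The least exponent beyond which this cohomology is non-zero is at most $\CD(\Lambda)$, and it can be smaller \cite{BP03}. This suggests a further problem.

\begin{question}
Among hyperbolic groups, is the critical exponent of the first $\ell^p$-cohomology an invariant of measure equivalence whenever it exceeds $2$?
\end{question}

\end{document}
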